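\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newtheorem{no}[teo]{Notation}
\newtheorem{es}[teo]{Example}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Rg}{\mathcal R}
\newcommand{\Ch}{\mathcal C}
\newcommand{\Sg}{\mathcal S}
\newcommand{\En}{\mathcal E}
\newcommand{\ee}{\mathbf e}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}

\title{Singularities of $H$-perimeter minimizing hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

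\begin{document}

\begin{abstract}
We prove that the boundary of an $H$-perimeter minimizer in the Heisenberg group $\Hn$, $n\ge2$, is a smooth non-characteristic hypersurface outside a closed subset of codimension at least $3$. This is optimal in $\mathbb H^2$. Outside a closed subset of codimension at least $4$ the boundary is a Euclidean Lipschitz hypersurface, of class $C^1$ if $n\le3$.
\end{abstract}
\keywords{Heisenberg groups; $H$-minimal hypersurfaces; stability; singular set; characteristic set}
\subjclass[2020]{49Q05, 49Q15, 53C17}
\maketitle
\tableofcontents

\section{Introduction}

An area minimizing boundary in Euclidean space is smooth outside a closed subset of codimension $7$, and this number cannot be improved. The proof combines De Giorgi's regularity theorem, the monotonicity formula, Simons' analysis of stable cones and Federer's dimension reduction; see \cite{Giusti,Maggi,Simon}.

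We study the same question for the $H$-perimeter in the Heisenberg group $\Hn$. The boundary of a minimizer has Hausdorff dimension $m:=2n+1$ for the homogeneous distance, and codimensions will be counted from $m$. There are two new difficulties. No monotonicity formula is available, so blow-ups cannot be assumed to be cones. Moreover, characteristic points behave as singularities, since blow-ups there are not vertical half-spaces. Their size cannot be deduced from moderate Euclidean regularity: the characteristic set of a $C^{1,1}$ hypersurface can have dimension arbitrarily close to $2n$; see \cite{Balogh}.

The regularity problem is surveyed in \cite{MontiNotes}. In $\mathbb H^1$ there are many non-smooth minimizers \cite{Ritore}. For $n\ge2$, Capogna, Citti and Manfredini \cite{CCM} proved the smoothness of those minimal intrinsic graphs which are limits of uniformly Lipschitz Riemannian minimal graphs. For general minimizers, Lipschitz approximation theorems and a height estimate are known \cite{Monti,MS,MV}. The curvature estimates of \cite{GPV} for stable hypersurfaces require structural assumptions, and these fail for the counterexamples to the Bernstein problem found by Giovannardi and Verzellesi \cite{GV}.

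Our starting point is Montefalcone's paper \cite{Mont}. Let $\varpi$ be the ratio between the vertical component of the normal and the length of its horizontal component. He showed that $\varpi$ solves the Jacobi equation on an $H$-minimal hypersurface, and deduced that non-characteristic domains are stable if $\varpi$ has a strict sign. We prove a local converse for minimizers: $\varpi$ has a strict sign near every singular point outside a set of codimension $4$. We then use this sign to measure the singular set. The plan is as follows.

In Section \ref{s:approx} we approximate a given minimizer by stable Riemannian hypersurfaces of small mean curvature. Riemannian approximation goes back to \cite{Pauls,CHY}. A penalization selecting a given set is used in \cite{CKL} for the isoperimetric problem.

In Section \ref{s:stab} we test stability with the Jacobi fields of all left translations at once. This gives curvature estimates and a weighted Sobolev-type inequality which are uniform in the approximation. We then run a De Giorgi iteration on the Gauss map, in the spirit of Bellettini's approach \cite{Bell} to the theorem of Schoen and Simon \cite{SS}.

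Section \ref{s:crit} contains two regularity criteria. The first concerns flat minimizers. The second concerns minimizers with $\varpi>0$, and plays the role of the gradient estimate of \cite{BDM}.

In Section \ref{s:id} we exhibit, on minimal $t$-graphs, a vector field whose divergence is a sum of squares. This identity is the source of the number $3$.

In Section \ref{s:sing} we compare a minimizer with its vertical translates, adapting an argument from the theory of nonlocal minimal surfaces \cite{SV,CSV}. The number $4$ appears because the vertical direction has weight $2$. We arrive at the following result.

\begin{teo}\label{main}
Let $n\ge2$ and let $E$ be an $H$-perimeter minimizer in an open set $\Omega\subset\Hn$. Then $\partial E\cap\Omega$ is a disjoint union $\Rg\cup\Ch\cup\Sg$, with $\Sg$ and $\Ch\cup\Sg$ closed in $\Omega$, such that:
\begin{itemize}
\item[(i)] $\Rg$ is a $C^\infty$ non-characteristic $H$-minimal hypersurface containing the reduced boundary of $E$;
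\item[(ii)] near each point of $\Ch$, the set $\partial E$ is the graph $t=u(z)$ of a Lipschitz function; if $n\le3$, then $u$ is of class $C^1$ and $\Ch$ is the characteristic set of its graph;
\item[(iii)] $\dim\Sg\le 2n-3$;
\item[(iv)] $\dim\Ch\le 2n-2$, and $\Ha^{2n-2}(\Ch)=0$ if $n\ge3$.
\end{itemize}
\end{teo}

\begin{cor}\label{H2}
The boundary of an $H$-perimeter minimizer in $\mathbb H^2$ is a Euclidean $C^1$ hypersurface outside a closed set of dimension at most $1$. It is smooth and non-characteristic outside a closed set of dimension at most $2$, and the bound $2$ is attained.
\end{cor}

Examples are given in Section \ref{s:ex}. We do not know whether (iii) is optimal, or what the optimal bound in (iv) is for $n\ge3$.

\subsection{Heisenberg groups}
Throughout, $n\ge2$. Write $z=(x_1,y_1,\dots,x_n,y_n)\in\R^{2n}$, let $J$ be the complex structure with $Je_{2i-1}=e_{2i}$, and put $\omega_{ik}=\langle Je_i,e_k\rangle$. The group $\Hn$ is $\R^{2n}\times\R$ with the product
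\[(z,t)(\tilde z,\tilde t)=\big(z+\tilde z,\ t+\tilde t+\tfrac12\langle Jz,\tilde z\rangle\big).\]
The fields $T=\partial_t$ and $X_i=\partial_i+\frac12(Jz)_iT$ are left invariant, and $[X_i,X_k]=\omega_{ik}T$. The $X_i$ form an orthonormal frame of the horizontal bundle $H$, whose fibres we identify with $\R^{2n}$. We set $\nabla_H=(X_1,\dots,X_{2n})$. The fields $T$ and $X_i-(Jz)_iT$ are right invariant, so they generate left translations. We write $T_h(z,t)=(z,t+h)$ and $\delta_r(z,t)=(rz,r^2t)$.

Balls $B_r(p)$ and $B_r=B_r(0)$, Hausdorff measures $\Ha^\alpha$ and dimensions refer to the Kor\'anyi distance. It is equivalent to the CC-distance, and locally it dominates a multiple of the Euclidean distance.

Write $z=(x_1,y_1,z')$ and let $\pi(z,t)=(y_1,z',t+\frac12x_1y_1)\in\R\times\mathbb H^{n-1}$. Then
\begin{equation}\label{push}
\pi_*X_1=0,\qquad \pi_*X_2=\partial_{y_1}+x_1\partial_t,\qquad \pi_*X_i=X_i\quad(i\ge3).
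\end{equation}
An \emph{intrinsic graph} is a set $\{x_1=\phi\circ\pi\}$. A \emph{$t$-graph} is a set $\{t=u(z)\}$. The word Lipschitz always has its Euclidean meaning.

\subsection{Perimeter minimizers}\label{s:min}
If $E$ has locally finite $H$-perimeter, we write $\nabla_H\chi_E=-\nu_E\sigma_E$ with $\sigma_E=|\nabla_H\chi_E|$. For a bounded open set $U$ let
\[\df(E,U)=\sup\{\sigma_E(U)-\sigma_F(U):E\triangle F\Subset U\}.\]
This quantity is monotone in $U$ and superadditive on disjoint open sets. We call $E$ a \emph{minimizer} in $\Omega$ if $\df(E,U)=0$ for all $U\Subset\Omega$, and an \emph{entire} minimizer if $\Omega=\Hn$. By the coarea formula, $\chi_E$ then also minimizes the horizontal variation among functions. Applying the coarea formula to $\chi_E+\eta(\chi_F-\chi_E)$ gives, for arbitrary $E,F$ and Lipschitz $0\le\eta\le1$ compactly supported in $U$,
\begin{equation}\label{cut}
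\int\eta\,d\sigma_E\le\int\eta\,d\sigma_F+\int|\nabla_H\eta|\,|\chi_E-\chi_F|+\df(E,U).
\end{equation}
It follows that an $L^1_{loc}$ limit of sets with locally bounded perimeters, whose deficits tend to zero, is a minimizer.

We represent a minimizer by an open set $E$ with $\partial E=\operatorname{spt}\sigma_E$ in $\Omega$. We shall use the following known results.

\begin{itemize}
\item[(P1)] If $p\in\partial E$ and $B_{2r}(p)\subset\Omega$, then $\sigma_E(B_r(p))$ is comparable to $r^m$, and both $E$ and its complement fill a definite fraction of $B_r(p)$. Every sequence of minimizers has a subsequence converging in $L^1_{loc}$ to a minimizer, and the perimeter measures converge weakly; see \cite[Appendix A]{MV}. A \emph{blow-up} at $p$ is a limit of $\delta_{1/r_k}(p^{-1}E)$ with $r_k\to0$.
\item[(P2)] At each point of the reduced boundary, hence $\sigma_E$-a.e., the blow-up is a vertical half-space \cite{FSSC}.
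\item[(P3)] Let $g_\epsilon$ be the Riemannian metric making $X_1,\dots,X_{2n},\epsilon T$ orthonormal. Suppose that smooth functions $\phi_j$ are locally bounded in $C^1$ and converge to $\phi$, and that their intrinsic graphs are $g_{\epsilon_j}$-minimal with $\epsilon_j\to0$. Then $\phi$ is smooth \cite[Theorem 1.2]{CCM}.
\item[(P4)] If two smooth non-characteristic $H$-minimal hypersurfaces touch, one lying on one side of the other, then they coincide near the contact point \cite[Theorem C]{CCHY}. If such a hypersurface is connected and $\varpi\ge0$, then $\varpi>0$ or $\varpi\equiv0$. This is Bony's maximum principle \cite{Bony} for the Jacobi equation of \cite[Section 5]{Mont}; the horizontal tangent fields satisfy H\"ormander's condition because $n\ge2$.
\item[(P5)] Suppose that the Euclidean distributional gradient of $\chi_E$ is a measure with values in a cone $\{\xi:\langle\xi,e\rangle\ge c|\xi|\}$, where $|e|=1$ and $c>0$. Then $\partial E$ is locally a Lipschitz graph in the direction $e$, with constant depending only on $c$; see \cite[Chapter 4]{Giusti}.
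\end{itemize}

\begin{defi}
Let $\Rg(E)$ be the set of points of $\partial E$ near which $\partial E$ is a smooth non-characteristic hypersurface, and let $\Sigma(E)=(\partial E\cap\Omega)\setminus\Rg(E)$. Let $\Ch(E)$ be the set of points of $\Sigma(E)$ near which $\partial E$ is a Lipschitz $t$-graph, and let $\Sg(E)=\Sigma(E)\setminus\Ch(E)$.
\end{defi}

The sets $\Sigma(E)$ and $\Sg(E)$ are relatively closed. The hypersurface $\Rg(E)$ is $H$-minimal. If $E=\{f<0\}$ near one of its points, with $df\ne0$, then $\varpi=Tf/|\nabla_Hf|$ there.

\section{Riemannian approximation and variational formulae}\label{s:approx}

Let $\sigma^\epsilon_F=|(\nabla_H\chi_F,\epsilon T\chi_F)|$. This is $\epsilon$ times the perimeter measure of $F$ for $g_\epsilon$.

\begin{defi}
Let $U$ be bounded and open, let $0<\epsilon\le1$, and let $g$ be a smooth function with $\beta:=\|g\|_{C^1(U)}\le1$. A set $F$ is \emph{admissible} in $U$, with data $(\epsilon,g)$, if it minimizes $\sigma_F^\epsilon(U)-\int_{F\cap U}g$ under compactly supported perturbations. Admissible sets $F_j$ form an \emph{approximating sequence} for a minimizer $E$ in $U$ if $\epsilon_j\to0$, $\beta_j\to0$, $F_j\to E$ in $L^1(U)$ and $\sigma_j:=\sigma^{\epsilon_j}_{F_j}\rightharpoonup\sigma_E$ in $U$.
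\end{defi}

Left translations and dilations preserve approximating sequences, up to discarding finitely many terms.

\begin{lemma}\label{approx}
Let $E$ be a minimizer in $\Omega$, let $U\Subset\Omega$ be open, and let $K\subset U$ be compact, possibly empty. There are a minimizer $E'$ in $\Omega$, equal to $E$ outside $K$, and an approximating sequence for $E'$ in $U$ with $g_j=0$ on $K$.
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$ and $\eta=1$ on $U$. Take a smooth $\lambda\ge0$ on $\Omega$ which vanishes exactly on $\partial E\cup K$, and to infinite order there. Among subsets of $\{\eta>0\}$, minimize
\[\mathcal F_{\epsilon,j}(F)=\int\eta\,d\sigma^\epsilon_F+\int_{\{\eta>0\}}\big(|\nabla_H\eta|+\lambda/j\big)|\chi_F-\chi_E|.\]
Minimizers exist by the direct method. For large $j$ they are admissible in $U$, with the smooth function $g_j=\lambda(2\chi_E-1)/j$.

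By the coarea formula, the minimum does not change if $\chi_F$ is replaced by functions with values in $[0,1]$. Using group mollifications of $\chi_E$ we get $\limsup_{\epsilon\to0}\min\mathcal F_{\epsilon,j}\le\int\eta\,d\sigma_E$. So we can choose $\epsilon_j\le1/j$ and minimizers $F_j$ with
\[\mathcal F_{\epsilon_j,j}(F_j)\le\int\eta\,d\sigma_E+j^{-2}.\]
Since $\sigma_j\ge\sigma_{F_j}$, inequality \eqref{cut}, applied with $(\eta-\tau)_+$ and $\tau\downarrow0$, gives $\int\lambda|\chi_{F_j}-\chi_E|\le1/j$.

A subsequence of $F_j$ converges to a set $E'$. Since $|\partial E|=0$ by (P1), we have $E'=E$ outside $K$, and we extend $E'$ by $E$. Moreover
\[\int\eta\,d\sigma_{E'}\le\liminf\int\eta\,d\sigma_j\le\limsup\int\eta\,d\sigma_j\le\int\eta\,d\sigma_E.\]
The minimality of $E$ forces equality. Hence $E'$ is a minimizer and $\sigma_j\rightharpoonup\sigma_{E'}$ in $U$.
\end{proof}

\begin{no}
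Let $F$ be admissible. By the Riemannian regularity theory \cite{Simon,Maggi}, its reduced boundary $S$ is smooth and has mean curvature $g$, and $\overline S\setminus S$ has Euclidean dimension at most $2n-7$. We write $\sigma=\sigma_F^\epsilon$. The symbols $\nabla$ and $\Delta$ denote the gradient and the Laplacian of $(S,g_\epsilon)$. In the frame $(Z_1,\dots,Z_m)=(X_1,\dots,X_{2n},\epsilon T)$, we write the outer unit normal as
\[N=(\nu,\epsilon w),\qquad\text{so that}\qquad\nabla_H\chi_F=-\nu\sigma,\qquad T\chi_F=-w\sigma.\]
The Euclidean gradient of $\chi_F$ is $-(\nu-\frac12wJz,w)\sigma$. We put $|\nabla N|^2=\sum_a|\nabla N_a|^2$ and
\[\mathcal B=|\mathrm{II}|^2+\mathrm{Ric}(N,N),\qquad L=\Delta+\mathcal B+Ng,\qquad G=(\nu-wJz,\ w)\in\R^{2n+1}.\]
\end{no}

The second variation formula gives the stability inequality
\begin{equation}\label{stab}
\int(\mathcal B+Ng)\xi^2\,d\sigma\le\int|\nabla\xi|^2\,d\sigma.
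\end{equation}

\begin{oss}
The set $\overline S\setminus S$ has zero $W^{1,2}$-capacity. For fixed $\epsilon$ the maps $N$ and $G$ are locally bounded, and \eqref{stab} shows that their gradients are locally square integrable. Thus, in \eqref{stab} and in the integrations by parts below, we may use any bounded function in $W^{1,2}(S)$ vanishing outside a compact subset of $U$. We call these \emph{test functions}.
\end{oss}

\begin{lemma}\label{jac}
If $F$ is admissible in $B_4$, then $|LG|\le C(n)\beta$ and
\begin{equation}\label{B}
\mathcal B=|\nabla N|^2+|\nu|^2w^2-2\langle J\nu,\nabla w\rangle,\qquad|\nabla N|^2\ge\tfrac{n-1}2w^2.
\end{equation}
\end{lemma}

\begin{proof}
The components of $G$ are the normal components of the Killing fields $X_i-(Jz)_iT$ and $T$. For a Killing field $K$ one has $(\Delta+\mathcal B)\langle K,N\rangle=K^\top g$, that is, $L\langle K,N\rangle=Kg$. This proves the first claim.

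Let $f$ be the signed $g_\epsilon$-distance from $S$, and extend $N_a=Z_af$ and $w=Tf$. Put $\omega_{ab}=0$ if $a$ or $b$ equals $m$, and sum over repeated indices. The level sets of $f$ have mean curvature $Z_bZ_bf$, so $\mathcal B=-N_aZ_aZ_bZ_bf$. We have
\[Z_aZ_bZ_b=Z_bZ_bZ_a+2\omega_{ab}Z_bT,\]
and $|N|=1$ gives $N_aZ_bZ_bN_a=-\sum_{a,b}(Z_bN_a)^2$. Therefore $\mathcal B=\sum_{a,b}(Z_bN_a)^2-2(J\nu)w$. The vector $J\nu$ is tangent to $S$. The normal derivative of $N_b$ is $N_aZ_aZ_bf=N_a\omega_{ab}w=w(J\nu)_b$. This proves the identity.

Finally, $TS$ contains a $J$-invariant horizontal subspace of dimension $2n-2$. On it, the skew-symmetric part of the matrix $(Z_aN_b)$ is $\frac w2\omega$, whose squared norm is $\frac{n-1}2w^2$.
\end{proof}

For $\epsilon=0$ one has $w=\varpi$, and \eqref{B} becomes the potential in the second variation formula of \cite{Mont}.

\section{Some consequences of stability}\label{s:stab}

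In this section $F$ is admissible in $B_4$, and constants depend only on $n$ unless otherwise stated. Set
\[\Gamma=|G|,\qquad\widehat G=G/\Gamma,\qquad\ee=|\nabla\widehat G|^2,\qquad\mu=\Gamma^2\sigma,\qquad\En(\xi)=\int(|\nabla\xi|^2+\xi^2)\,d\mu.\]
Since $|\nu|^2+\epsilon^2w^2=1$, the function $\Gamma^2$ is comparable to $1+w^2$. By Lemma \ref{jac},
\begin{equation}\label{LGamma}
L\Gamma=\Gamma\ee+O(\beta),\qquad\dv(\Gamma^2\nabla\widehat G)=-\Gamma^2\ee\,\widehat G+O(\beta\Gamma).
\end{equation}
Inserting $\Gamma\xi$ in \eqref{stab}, we obtain for every test function $\xi$
\begin{equation}\label{wstab}
\int\ee\,\xi^2\,d\mu\le\int|\nabla\xi|^2\,d\mu+C\beta\int\xi^2\,d\mu.
\end{equation}

\begin{lemma}\label{curv}
Let $\gamma_0=21/10$. For every test function $\xi$,
\begin{equation}\label{hardy}
\int\big(\Gamma^{\gamma_0}+\Gamma^2\ee+|\nabla N|^2+\Gamma^{-2}|\nabla w|^2\big)\xi^2\,d\sigma\le C\En(\xi).
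\end{equation}
Moreover
\begin{equation}\label{apriori}
\int_{B_3}\big(\Gamma^{\gamma_0}+\Gamma^2\ee+|\nabla N|^2+\Gamma^{-2}|\nabla w|^2\big)\,d\sigma\le C\sigma(B_{7/2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=\nabla\log\Gamma$. Since $w=\Gamma\widehat G_m$, we have
\begin{equation}\label{gradw}
|\nabla w|\le|w||\Lambda|+\Gamma\sqrt\ee.
\end{equation}
By \eqref{LGamma}, $\Delta\log\Gamma=\ee-\mathcal B-|\Lambda|^2+O(1)$. We multiply by $\Gamma^{1/10}\xi^2$ and integrate:
\[\int\Gamma^{1/10}\big(\mathcal B+\tfrac9{10}|\Lambda|^2\big)\xi^2\,d\sigma\le\int\Gamma^{1/10}\big((\ee+C)\xi^2+2|\xi||\nabla\xi||\Lambda|\big)\,d\sigma.\]
By \eqref{B} and \eqref{gradw},
\begin{align*}
\mathcal B+\tfrac9{10}|\Lambda|^2&\ge\tfrac12|\nabla N|^2+\tfrac54|\nu|^2w^2-2|\nu||w||\Lambda|+\tfrac9{10}|\Lambda|^2-2\Gamma\sqrt\ee\\
&\ge\tfrac12|\nabla N|^2+\tfrac1{10}|\Lambda|^2-2\Gamma\sqrt\ee.
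\end{align*}
Young's inequality and \eqref{wstab} now give $\int\Gamma^{1/10}(|\nabla N|^2+|\Lambda|^2)\xi^2\,d\sigma\le C\En(\xi)$. Since $\Gamma^2\le C(1+|\nabla N|^2)$, this yields \eqref{hardy}, in view of \eqref{wstab} and \eqref{gradw}.

Now take $\xi=\eta^{21}$, where $\eta$ is a cutoff between $B_3$ and $B_{7/2}$. By H\"older's inequality,
\[\En(\xi)\le C\int\Gamma^2\eta^{40}\,d\sigma\le C\Big(\int\Gamma^{\gamma_0}\xi^2\,d\sigma\Big)^{20/21}\sigma(B_{7/2})^{1/21}.\]
Together with \eqref{hardy}, this gives \eqref{apriori}.
\end{proof}

\begin{lemma}\label{sob}
For every test function $\xi$,
\begin{equation}\label{MS}
\|\xi\|_{L^{1+1/2n}(\sigma)}\le C\int\big(|\nabla\xi|+|\nabla N||\xi|\big)\,d\sigma.
\end{equation}
Moreover, with $\kappa=1/(21m)$,
\begin{equation}\label{FK}
\int\xi^2\,d\mu\le C\mu(\{\xi\ne0\})^\kappa\,\En(\xi).
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be the integral on the right of \eqref{MS}. By \eqref{B}, it controls $\int|w||\xi|\,d\sigma$. By approximation, and by a partition of unity in the variable $N$, we may assume that $0\le\xi\in C_c^\infty(S)$ and that $|N_a|\ge c$ on its support for one index $a$.

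\emph{Case $a\le2n$.} After a unitary rotation, $a=1$. Near the support of $\xi$, the map $\pi|_S$ is a local diffeomorphism which pulls Lebesgue measure back to $|N_1|\sigma$. Let $\tilde\xi$ be the sum of $\xi$ over the fibres of $\pi$. The fields $X_i-(N_i/N_1)X_1$ are bounded and tangent to $S$. So \eqref{push} gives $\int|X_i\tilde\xi|\le CI$ for $i\ge3$.

On each sheet $x_1$ is a function with $\partial_tx_1=-w/N_1$, and
\[\partial_{y_1}\xi=(\partial_{y_1}+x_1\partial_t)\xi-\partial_t(x_1\xi)+\xi\,\partial_tx_1.\]
Summing over the sheets and integrating, we get $\sup_{y_1}\int\tilde\xi\,dz'dt\le CI$. H\"older's inequality and the Sobolev inequality of $\mathbb H^{n-1}$, whose homogeneous dimension is $2n$ (see \cite{GN}), give
\[\int\xi^{1+1/2n}d\sigma\le C\int\|\tilde\xi(y_1,\cdot)\|_{2n/(2n-1)}\|\tilde\xi(y_1,\cdot)\|_1^{1/2n}\,dy_1\le CI^{1+1/2n}.\]

\emph{Case $a=m$.} Now $|w|$ is comparable to $1/\epsilon$. We project onto $\R^{2n}$, so that $dz=|w|\,d\sigma$, and define $\tilde\xi$ as before. The fields $X_i-(N_i/N_m)\epsilon T$ are bounded and tangent. Hence $\int|D\tilde\xi|\le CI/\epsilon$ and $\int\tilde\xi\le CI$. By the Euclidean Sobolev inequality,
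\[\int\xi^{1+1/2n}d\sigma\le C\epsilon\,\|\tilde\xi\|_{2n/(2n-1)}\|\tilde\xi\|_1^{1/2n}\le CI^{1+1/2n}.\]

This proves \eqref{MS}. Applying it to $\xi^2$ and using \eqref{hardy}, we find $\int\xi^2d\sigma\le C\sigma(\{\xi\ne0\})^{1/m}\En(\xi)$. Finally,
\[\int\xi^2\,d\mu\le\Big(\int\Gamma^{\gamma_0}\xi^2\,d\sigma\Big)^{20/21}\Big(\int\xi^2\,d\sigma\Big)^{1/21},\]
and \eqref{FK} follows from \eqref{hardy} and $\sigma\le C\mu$.
\end{proof}

Fix a unit vector $V\in\R^{2n+1}$ and put $v=\langle\widehat G,V\rangle$. For $0<k<1$ let $\zeta=(k-v)_+$, and let $\eta$ be a cutoff function. Testing \eqref{LGamma} with $\zeta\eta^2V$ gives
\begin{equation}\label{cacc}
\int|\nabla(\zeta\eta)|^2d\mu\le\int\zeta^2|\nabla\eta|^2d\mu-\int\ee\,v\,\zeta\eta^2d\mu+C\beta\int\zeta\eta^2d\mu.
\end{equation}
We add \eqref{wstab} with $\xi=\zeta\eta$. Since $\zeta+v=k$ where $\zeta>0$, and $\zeta\le2$, we get
\begin{equation}\label{cacc2}
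k\int\ee\,\zeta\eta^2d\mu\le\int\zeta^2|\nabla\eta|^2d\mu+C\beta\int\zeta\eta^2d\mu.
\end{equation}

\begin{lemma}\label{DG}
Let $0<k'<k<1$ and $\frac12\le r\le1$. There is $\delta=\delta(n,k,k')>0$ such that $\mu(\{v<k\}\cap B_{2r})\le\delta$ implies $v\ge k'$ on $S\cap B_r$.
\end{lemma}

\begin{proof}
Let $k_i=k'+2^{-i}(k-k')$, $r_i=r(1+2^{-i})$ and $M_i=\mu(\{v<k_i\}\cap B_{r_i})$. Let $\eta$ be a cutoff between $B_{r_{i+1}}$ and $B_{r_i}$, and let $\xi=\eta(k_i-v)_+^{3/2}$. Since $|\nabla v|^2\le\ee$, inequality \eqref{cacc2} gives $\En(\xi)\le C4^iM_i/k'$. By \eqref{FK},
\[(k_i-k_{i+1})^3M_{i+1}\le C4^iM_i^{1+\kappa}/k'.\]
Hence $M_i\to0$ if $M_0$ is small enough.
\end{proof}

\section{Two regularity criteria}\label{s:crit}

An index $j$ will indicate the objects attached to an approximating sequence $F_j$. For such a sequence in $B_4$, the right-hand side of \eqref{apriori} is bounded. As $\gamma_0>2$, subsets of $B_3$ with small $\sigma_j$-measure have uniformly small $\mu_j$-measure.

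\begin{oss}\label{Lp}
Let $E$ be a minimizer. For every approximating sequence we have $w_j\sigma_j\to-T\chi_E$ in distributions and $\sigma_j\rightharpoonup\sigma_E$. By duality, a uniform bound for $w_j$ in $L^\gamma(\sigma_j)$, with $\gamma>1$, shows that $-T\chi_E$ has a density in $L^\gamma(\sigma_E)$. This density equals $\varpi$ on $\Rg(E)$, and we keep the same symbol for it. By Lemma \ref{approx} with $K=\emptyset$ and by \eqref{apriori}, we always have
\[T\chi_E=-\varpi\sigma_E,\qquad\varpi\in L^{\gamma_0}_{loc}(\sigma_E).\]
\end{oss}

\begin{teo}\label{flat}
For every small $\tau>0$ there is $\delta>0$ with the following property. Let $E$ be a minimizer in $B_8$ with $|(E\triangle\{x_1<0\})\cap B_8|<\delta$. Then:
\begin{itemize}
\item[(i)] every approximating sequence for $E$ in $B_4$ satisfies $|\nu_j-e_1|+|w_j|\le\tau$ on $S_j\cap B_1$ for large $j$;
\item[(ii)] $\partial E\cap B_1\subset\Rg(E)$.
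\end{itemize}
\end{teo}

\begin{proof}
\textbf{Step 1.} If (i) fails for every $\delta$, a diagonal argument and (P1) produce an approximating sequence for $\{x_1<0\}$ all of whose terms violate the bound. We show that this is impossible.

Let $\eta$ be a cutoff between $B_2$ and $B_3$. The measures $\sigma_j$ and $\langle\nu_j,e_1\rangle\sigma_j$ have the same weak limit. So $|\nu_j-e_1|^2\le2-2\langle\nu_j,e_1\rangle$ has integral tending to zero on $B_3$. Since $[X_3,X_4]=T$, the divergence theorem gives, on any admissible set,
\[\int w\psi\,d\sigma=\int(N_3X_4-N_4X_3)\psi\,d\sigma.\]
The field on the right is tangent to $S$ and has length at most $|\nu-e_1|$. Taking $\psi=\eta w_j/\Gamma_j$ and using \eqref{apriori}, we get $\int\eta\,w_j^2\,\Gamma_j^{-1}d\sigma_j\to0$. Thus $\widehat G_j\to(e_1,0)$ in measure on $B_2$. By Lemma \ref{DG}, the convergence is uniform on $B_1$. This contradiction proves (i).

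\textbf{Step 2.} Fix a small $\tau$ and a point $p\in\partial E\cap B_1$. Apply Lemma \ref{approx} in $B_4$, first with $K=\emptyset$ and then with $K$ a small closed ball centred at $p$. If this ball is small enough, the resulting minimizer $E'$ satisfies the hypothesis too.

By (i) and (P5), in a fixed neighbourhood of $p$ the boundaries of $E$, of $E'$ and of their approximations are graphs in the direction $e_1$ with small Lipschitz constant. They are therefore uniformly Lipschitz graphs also along $X_1$, and along the right invariant field $X_1+y_1T$. The approximations are smooth there, by elliptic regularity. Those of $E'$ are $g_{\epsilon_j}$-minimal in the interior of $K$. By (P3), $\partial E'$ is a smooth intrinsic graph in the interior of $K$. It remains to prove that $E'=E$.

\textbf{Step 3.} In the coordinates $(x_1,y_1,z',\tilde t)$, with $\tilde t=t-\frac12x_1y_1$, we have $X_1=\partial_{x_1}-y_1\partial_{\tilde t}$ and $X_2=\partial_{y_1}$. Near $p$ write $E=\{x_1<\psi\}$ and $E'=\{x_1<\psi'\}$, where $\psi,\psi'$ are Lipschitz functions of $(y_1,z',\tilde t)$. The perimeter of $E$ is $\int|\mathbf n(\psi)|$, where
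\[\mathbf n(\psi)=(1+y_1\psi_{\tilde t},\,-\psi_{y_1},\,-X_3\psi,\dots,-X_{2n}\psi)\]
is affine in $\psi$. Comparison with $(\psi+\psi')/2$ shows that $\mathbf n(\psi')$ is parallel to $\mathbf n=\mathbf n(\psi)$ almost everywhere.

Let $f=\psi'-\psi$, regarded as independent of $x_1$. Then $\nabla_Hf=\mathbf n(\psi)-\mathbf n(\psi')$ is parallel to $\mathbf n$. So the tangent field $X_3-(\mathbf n_3/\mathbf n_1)X_1$ annihilates $f$ almost everywhere on $\partial E$. Transport $f|_{\partial E}$ by the bi-Lipschitz map $\pi|_{\partial E}$. By \eqref{push}, we obtain a compactly supported Lipschitz function annihilated by $X_3$. Hence $f=0$.
\end{proof}

By (P2), the reduced boundary is contained in $\Rg(E)$, and $\sigma_E(\Sigma(E))=0$.

\begin{lemma}\label{strong}
Let $F_j$ be an approximating sequence for $E$ near $p\in\Rg(E)$. Extend $\varpi$ continuously to a neighbourhood of $p$. Then $\int|w_j-\varpi|^2d\sigma_j\to0$ on some neighbourhood of $p$.
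\end{lemma}

\begin{proof}
After a translation, a rotation and a dilation, Theorem \ref{flat} applies. Near $p$, the $S_j$ are then intrinsic graphs of uniformly Lipschitz functions $\phi_j$, which converge uniformly to a smooth $\phi$. On $S_j$ we have $\partial_t\phi_j=-w/N_1$, and $X_i\phi_j=-N_i/N_1$ for $i\ge3$.

Extend $\nu_E$ to a continuous unit field. As in Step 1 above, $\nu_j-\nu_E\to0$ in $L^2(\sigma_j)$. So $f_j=\phi_j-\phi$ satisfies $X_if_j\to0$ in $L^2$ for $i\ge3$. By \eqref{apriori}, $X_i\partial_tf_j$ is bounded in $L^2$. For a cutoff $\eta$, it follows that
\[\int\eta(\partial_tf_j)^2=\int\big(X_3f_j\,X_4(\eta\,\partial_tf_j)-X_4f_j\,X_3(\eta\,\partial_tf_j)\big)\to0.\qedhere\]
\end{proof}

\begin{teo}\label{graph}
Let $E$ be a minimizer in $B_8$ with $\varpi>0$ $\sigma_E$-a.e.\ in $B_4$.
\begin{itemize}
\item[(i)] For every approximating sequence for $E$ in $B_4$ there is $c>0$ such that $w_j\ge c$ on $S_j\cap B_{1/2}$ for large $j$.
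\item[(ii)] Let $E_k\to E$ be minimizers in $B_8$; the constant sequence is allowed. There is $c>0$ such that, for large $k$, we have $\varpi_{E_k}\ge c$ in $B_{1/2}$, and $\partial E_k\cap B_{1/2}$ is locally a Lipschitz $t$-graph.
\end{itemize}
\end{teo}

\begin{proof}
Take $V=e_m$, so that $v_j=w_j/\Gamma_j$. Put
\[M(k,r)=\limsup_j\mu_j(\{v_j<k\}\cap B_r).\]
Up to a set of small $\sigma_E$-measure, $\partial E\cap\overline{B_2}$ is covered by a compact subset of $\Rg(E)$ on which $\varpi$ has a positive lower bound. Lemma \ref{strong} therefore gives
\begin{equation}\label{small}
M(k,2)\to0\quad\text{as }k\to0.
\end{equation}
In particular, the negative parts $v_j^-\le1$ tend to zero in $L^2(B_2,\mu_j)$.

Let $\eta$ be a cutoff supported in $B_2$. Since $v_j^-\le(k-v_j)_+\le k+v_j^-$, inequality \eqref{cacc2} gives $\limsup_j\int\ee_jv_j^-\eta^2d\mu_j\le Ck$ for every $0<k<1$, with $C$ independent of $k$. Hence this integral tends to zero.

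Now \eqref{cacc} and \eqref{FK} yield, for $0<k'<k<1$ and $1\le r'<r\le2$,
\[(k-k')^2M(k',r')\le C(n)\frac{k^2}{(r-r')^2}M(k,r)^{1+\kappa}.\]
Thus $M_i=M\big(k(1+2^{-i})/2,\ 1+2^{-i}\big)$ satisfies $M_{i+1}\le C16^iM_i^{1+\kappa}$, with $C$ independent of $k$. By \eqref{small}, $M(k/2,1)=0$ for small $k$. Lemma \ref{DG} then gives $v_j\ge k/4$ on $S_j\cap B_{1/2}$ for large $j$. This proves (i).

If an approximating sequence for $E_k$ satisfies $w_j\ge c$ in $B_{1/2}$ for large $j$, then $\varpi_{E_k}\ge c$ there. So, if the lower bound in (ii) failed, a diagonal sequence would contradict (i). The graph property follows from (P5).
\end{proof}

\begin{cor}\label{usc}
Let $E_k\to E$ be minimizers in $\Omega$ and let $p_k\to p\in\Omega$. If $p_k\in\Sigma(E_k)$, then $p\in\Sigma(E)$. If $p_k\in\Sg(E_k)$, then $p\in\Sg(E)$.
\end{cor}

\begin{proof}
By (P1), $p\in\partial E$. If $p\in\Rg(E)$, Theorem \ref{flat} applies to $E_k$ at a fixed small scale. If $p\in\Ch(E)$, then $\varpi$ has a strict sign near $p$. So Theorem \ref{graph} applies at a fixed small scale, possibly to the complements.
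\end{proof}

\section{Geometric identities for $t$-graphs}\label{s:id}

Suppose that an admissible set is locally $\{t<u(z)\}$, with $u$ smooth. We regard $\nu$, $w$ and $g$ as functions of $z$. In this section $D$ and $\dv$ are the Euclidean operators of $\R^{2n}$. With $\mathbf n=\frac12Jz-Du$ and $A=-D^2u$, we have
\begin{gather*}
w=(\epsilon^2+|\mathbf n|^2)^{-1/2},\qquad\nu=w\mathbf n,\qquad dz=w\,d\sigma,\qquad\dv\nu=g,\\
D\nu=w(I-\nu\otimes\nu)(A+\tfrac12J),\qquad Dw=-w^2(A-\tfrac12J)\nu.
\end{gather*}

\begin{no}
Let $\rho=|\nu|$ and $s=1-\rho^2$. At a given point choose a unit vector $f_1$ with $\nu=\rho f_1$. Put $f_2=Jf_1$ and $H'=\{f_1,f_2\}^\perp$. Define
\[a=\langle Af_1,f_1\rangle,\qquad d=\langle Af_1,f_2\rangle-\tfrac12,\qquad l=\langle Af_2,f_2\rangle.\]
Let $\va$ and $\vb$ be the projections of $Af_1$ and $Af_2$ onto $H'$. Let $A'=A^++A^-$ be the block of $A$ on $H'$, where $A^+$ commutes and $A^-$ anticommutes with $J$.
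\end{no}

With this notation $Dw=-w^2\rho(af_1+df_2+\va)$, and $P=D\nu/w$ is given by
\begin{equation}\label{P}
\begin{aligned}
Pf_1&=sa\,f_1+(d+1)f_2+\va,\\
Pf_2&=sd\,f_1+lf_2+\vb,\\
P\xi&=s\langle\va,\xi\rangle f_1+\langle\vb,\xi\rangle f_2+A'\xi+\tfrac12J\xi\qquad(\xi\in H').
\end{aligned}
\end{equation}
Consider the $1$-form $\vartheta=\langle D\nu(\cdot),J\nu\rangle$ and the smooth vector fields
\begin{align*}
Y_1&=D\nu(\nu)&&=w\rho\,\big(sa\,f_1+(d+1)f_2+\va\big),\\
Y_2&=D(J\nu)(J\nu)-\dv(J\nu)\,J\nu&&=w\rho\,\big(-lf_1+(d+n)f_2+J\vb\big),\\
Y_3&=\vartheta(J\nu)\,\nu-\vartheta(\nu)\,J\nu&&=w\rho^3\big(lf_1-(d+1)f_2\big),\\
Y_4&=wJ\nu&&=w\rho\,f_2.
\end{align*}

\begin{lemma}\label{divs}
The following identities hold:
\begin{align*}
\dv Y_1={}&w^2\big[s^2a^2+l^2+2sd(d+1)+2s|\va|^2+2|\vb|^2+|A^+|^2+|A^-|^2-\tfrac{n-1}2\big]\\
&+\langle\nu,Dg\rangle,\\
\dv Y_2={}&w^2\big[2sd(d+1)-2sal-2(1+s)\langle J\va,\vb\rangle+|A^-|^2-|A^+|^2\\
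&\qquad+\tfrac{n-1}2-2(n-1)(1+\rho^2d)-(n-1)^2\big],\\
\dv Y_3={}&w^2\rho^2\big[3sal-4sd(d+1)+3\langle J\va,\vb\rangle-l^2-|\vb|^2+(n-1)(d+1)\big]\\
&+w\rho^2lg,\\
\dv Y_4={}&-w^2(n+2\rho^2d).
\end{align*}
\end{lemma}

\begin{proof}
We have $\dv Y_1=w^2\tr P^2+\langle\nu,Dg\rangle$, and $\tr P^2$ is read from \eqref{P}.

Next, $\dv Y_2=w^2\big(\tr(JP)^2-(\tr JP)^2\big)$. By \eqref{P},
\begin{align*}
\tr JP={}&-(d+1)+sd-(n-1)=-(n+\rho^2d),\\
\tr(JP)^2={}&(d+1)^2+s^2d^2-2sal-2(1+s)\langle J\va,\vb\rangle+|A^-|^2-|A^+|^2+\tfrac{n-1}2.
\end{align*}
This gives the second identity. It also gives the fourth, because $\dv Y_4=w^2\tr JP+\langle Dw,J\nu\rangle$.

For the third, we use
\[\dv Y_3=\mathrm d\vartheta(\nu,J\nu)+\vartheta([\nu,J\nu])+\vartheta(J\nu)\dv\nu-\vartheta(\nu)\dv(J\nu).\]
The form $\vartheta$ is dual to $w\rho((d+1)f_1+lf_2+\vb)$, and $\mathrm d\vartheta(\xi,\xi')=2w^2\langle JP\xi,P\xi'\rangle$. Also $[\nu,J\nu]=w\rho(JPf_1-Pf_2)$. Hence the four terms are $w^2\rho^2$ times, respectively,
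\begin{gather*}
2sal-2sd(d+1)+2\langle J\va,\vb\rangle,\\
-(d+1)^2-sd(d+1)+sal-l^2+\langle J\va,\vb\rangle-|\vb|^2,\\
lg/w,\qquad\text{and}\qquad(d+1)(d+1-sd+n-1).
\end{gather*}
Their sum is the stated expression.
\end{proof}

In $\dv(Y_1-Y_2)$ the term $|A^-|^2$ cancels. As $s\to0$, nothing is left to control the mixed term $\langle J\va,\vb\rangle$. The field $Y_3$ removes it, and $Y_4$ then removes the remaining term linear in $d$.

\begin{prop}\label{sos}
The field $Y=Y_1-Y_2-\frac23Y_3+\frac23(n-1)Y_4$ satisfies
\begin{equation}\label{divY}
\dv Y=w^2\mathcal Q+\langle\nu,Dg\rangle-\tfrac23w\rho^2lg,
\end{equation}
where
\begin{align*}
\mathcal Q={}&s^2(a+l)^2+(\tfrac53+s)\rho^2l^2+2|A^+|^2+2s|J\va+\vb|^2+\tfrac83\rho^2|\vb|^2\\
&+\tfrac83\rho^2s(d+\tfrac12)^2+\tfrac23s(n-2+s)+\tfrac13(n-1)(n-2).
\end{align*}
\end{prop}

\begin{proof}
By Lemma \ref{divs} and $\rho^2+s=1$, the coefficient of $w^2$ in $\dv Y$ is
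\begin{align*}
&s^2a^2+2s^2al+(1+\tfrac23\rho^2)l^2+2|A^+|^2+2s|\va|^2+4s\langle J\va,\vb\rangle+(2+\tfrac23\rho^2)|\vb|^2\\
&\quad+\tfrac83\rho^2sd(d+1)+\tfrac13(n-1)(n-2\rho^2).
\end{align*}
Completing the squares gives $\mathcal Q$.
\end{proof}

Note that
\begin{equation}\label{Qctrl}
\rho^2(s^2a^2+l^2+|\vb|^2)\le C\mathcal Q.
\end{equation}
For $n=2$ the constant term of $\mathcal Q$ vanishes, and we need a second field.

\begin{lemma}\label{second}
Let $n=2$ and $0<\theta<1$, and put $Y'=Y_1-Y_2-Y_3+\frac{1-\theta}2Y_4$. Then
\[w^\theta\dv(w^{-\theta}Y')\ge\tfrac7{16}\theta w^2-C_\theta\big(w^2\mathcal Q+g^2+|Dg|\big).\]
\end{lemma}

\begin{proof}
We have $Y'=Y-\frac13Y_3-(\frac16+\frac\theta2)Y_4$, and also
\[Y'=w\rho\big(s(a+l)f_1+(\rho^2d+\tfrac{1-\theta}2-s)f_2+\va-J\vb\big).\]
The quantity to be estimated is $\dv Y'-\theta w^{-1}\langle Dw,Y'\rangle$. We compute the first term from the first expression, and the second term from the second. By \eqref{divY} and \eqref{Qctrl}, up to an error $O(w^2\mathcal Q+g^2+|Dg|)$ the result is $w^2$ times
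\begin{align*}
&\theta\big[1+(\tfrac{3-\theta}2-s)\rho^2d+\rho^4d^2\big]+\tfrac s3\big[1+4\rho^2d(d+1)\big]\\
&\quad+\rho^2\big[\theta|\va|^2-(1-\theta)\langle J\va,\vb\rangle\big]+\theta\rho^2sa^2.
\end{align*}
The first bracket is at least $1-\frac9{16}$, since $0\le\frac{3-\theta}2-s\le\frac32$. The second bracket is non-negative. The third is at least $-|\vb|^2/(4\theta)$, and we use \eqref{Qctrl} once more.
\end{proof}

\begin{teo}\label{L3}
Let $E$ be a minimizer and let $p\in\Ch(E)$. In a neighbourhood of $p$ we have $\varpi\in L^\gamma(\sigma_E)$ for every $\gamma<3$. If $n\ge3$, this also holds for $\gamma=3$.
\end{teo}

\begin{proof}
After rescaling, and possibly passing to the complement, Theorem \ref{graph} applies with $p=0$. By (P5), near $0$ an approximating sequence consists of subgraphs of uniformly Lipschitz functions $u_j$ on a fixed ball $O\subset\R^{2n}$, with $w_j\ge c$. These functions are smooth by elliptic regularity. We drop the index $j$. The function $g(z,u(z))$ is uniformly bounded in $C^1(O)$.

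The vector $f_2$ and the vectors of $H'$ are orthogonal to $\nu$, so their horizontal lifts are tangent to $S$. Hence
\[w(|l|+|\vb|+|A'|)\le C|\nabla N|,\qquad w^2\rho(|d|+|\va|)\le C|\nabla w|.\]
Moreover $w(sa+l+\tr A')=g$. Therefore $|Y_i|\le C(w+|\nabla N|+|\nabla w|/w)$. Since $dz=w\,d\sigma$, estimate \eqref{apriori} gives $\int_O|Y_i|\,dz\le C$ uniformly in $j$.

Let $O''\Subset O'\Subset O$ be concentric balls. We integrate \eqref{divY} against a cutoff, and absorb its last term by \eqref{Qctrl}. This gives
\[\int_{O'}w^2\mathcal Q\,dz\le C.\]
If $n\ge3$, then $\mathcal Q\ge\frac23$, so $w^3d\sigma=w^2dz$ has bounded integral over $O'$. If $n=2$, we multiply the inequality of Lemma \ref{second} by $w^{-\theta}\le c^{-\theta}$ and integrate against a cutoff. We obtain $\int_{O''}w^{2-\theta}dz\le C_\theta$, which is a bound for $w$ in $L^{3-\theta}(\sigma)$. Remark \ref{Lp} concludes the proof.
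\end{proof}

\section{The singular set}\label{s:sing}

We shall use only one step of Federer's reduction argument \cite{Fed70}, so blow-ups need not be cones. A blow-up is \emph{dyadic} if the radii $r_k$ are powers of $2$.

\begin{lemma}\label{red}
Let $\mathcal X$ stand for $\Sigma$ or for $\Sg$, and let $\alpha>0$. At $\Ha^\alpha$-a.e.\ point of $\mathcal X(E)$ there is a dyadic blow-up $E_\infty$ with $\Ha^\alpha(\mathcal X(E_\infty))>0$.
\end{lemma}

\begin{proof}
Let $\Ha^\alpha_\infty$ be the Hausdorff content. By \cite[2.10.19]{Fed}, at $\Ha^\alpha$-a.e.\ $p\in\mathcal X(E)$ we have $\Ha^\alpha_\infty(\mathcal X(E)\cap B_{r_k}(p))\ge cr_k^\alpha$ for some radii $r_k\to0$, which may be taken dyadic. Pass to a convergent subsequence $E_k\to E_\infty$ of the rescaled sets. By Corollary \ref{usc}, every open cover of $\mathcal X(E_\infty)\cap\overline{B_1}$ covers $\mathcal X(E_k)\cap\overline{B_1}$ for large $k$. Hence $\Ha^\alpha_\infty(\mathcal X(E_\infty))\ge c$.
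\end{proof}

\begin{lemma}\label{vert}
Let $E$ be a minimizer with $T\chi_E=0$ in an open set $U$. Then $\Sigma(E)\cap U$ is empty if $n\le3$, and has dimension at most $2n-6$ if $n\ge4$.
\end{lemma}

\begin{proof}
Locally $E=E_*\times I$, with $E_*\subset\R^{2n}$ and $I$ an interval. Fix an interval $I'\Subset I$, and replace $E_*$ by a compact perturbation $F_*$ for $t\in I'$. Minimality gives, for the Euclidean perimeter,
\[|I'|\operatorname{Per}(E_*)\le|I'|\operatorname{Per}(F_*)+C|E_*\triangle F_*|.\]
By the regularity theory for such sets \cite[Part III]{Maggi}, $\partial E_*\setminus\partial^*E_*$ is empty if $2n\le7$, and has Euclidean dimension at most $2n-8$ otherwise. Over $\partial^*E_*$ the blow-ups of $E$ are half-spaces, so Theorem \ref{flat} applies. Taking the product with $I$ adds $2$ to the dimension.
\end{proof}

\begin{lemma}\label{dim}
If $1<\gamma\le3$ and $\varpi\in L^\gamma_{loc}(U,\sigma_E)$, then $\Ha^{m-\gamma}(\Sigma(E)\cap U)=0$.
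\end{lemma}

\begin{proof}
The measure $|\varpi|^\gamma\sigma_E$ vanishes on $\Sigma(E)$. By \cite[2.10.19]{Fed}, $r^{\gamma-m}\int_{B_r(p)}|\varpi|^\gamma d\sigma_E\to0$ at $\Ha^{m-\gamma}$-a.e.\ $p\in\Sigma(E)\cap U$. At such a point, H\"older's inequality gives $r^{1-m}|T\chi_E|(B_r(p))\to0$. So every blow-up satisfies $T\chi_{E_\infty}=0$. Since $m-\gamma>2n-6$, the claim follows from Lemmas \ref{red} and \ref{vert}.
\end{proof}

In particular, taking $\gamma=\gamma_0>2$, we see that for every minimizer
\begin{equation}\label{null}
\Sigma(E)\ \text{has zero Euclidean $(2n-1)$-dimensional measure.}
\end{equation}

\subsection{Comparison with vertical translates}

\begin{defi}
An entire minimizer $E$ has \emph{property} (T) if $E\cup T_hE$ and $E\cap T_hE$ are entire minimizers for every $h\in\R$.
\end{defi}

\begin{lemma}\label{trans}
Let $E$ be a minimizer in $\Omega$ and let $\alpha>m-4$. At $\Ha^\alpha$-a.e.\ point of $\partial E\cap\Omega$, every dyadic blow-up has property {\rm(T)}.
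\end{lemma}

\begin{proof}
Fix open sets $U_0\Subset U_1\Subset U_2\Subset\Omega$ and $\eta\in C_c^\infty(U_2)$ equal to $1$ near $\overline{U_1}$. The brackets of $\eta T-J\nabla_H\eta$ with the fields $X_i$ are horizontal. So its flow $\Phi_h$ preserves $H$, and (compare \cite{MontiNotes})
\[\sigma_{\Phi_hE}(U_2)=\int_{U_2}|\det D\Phi_h|\,\big|(D\Phi_h|_H)^{-\top}\nu_E\big|\,d\sigma_E.\]
This is a smooth function of $h$ with a minimum at $h=0$. It is therefore at most $\sigma_E(U_2)+Ch^2$.

The sets $E\cup\Phi_hE$ and $E\cap\Phi_hE$ are competitors for $E$. The sum of their perimeters is at most $\sigma_E(U_2)+\sigma_{\Phi_hE}(U_2)$. For small $h$ we have $\Phi_hE=T_hE$ in $U_1$. Hence
\begin{equation}\label{h2}
\mathcal D_h(U_1)\le Ch^2,\qquad\text{where}\quad\mathcal D_h(U):=\df(E\cup T_hE,U)+\df(E\cap T_hE,U).
\end{equation}

Fix $h\in\mathbb Q$ and an integer $i\ge1$. For small $r=2^{-k}$ let
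\[W_k=\{p\in U_0:\mathcal D_{hr^2}(B_{ir}(p))>r^m/i\}.\]
By \eqref{h2} and superadditivity, a family of disjoint balls of radius $ir$ centred in $W_k$ has at most $C_{h,i}\,r^{4-m}$ members. So $W_k$ is covered by that many balls of radius $2ir$. Since $\sum_k2^{-k(\alpha+4-m)}<\infty$, the set $\limsup_kW_k$ is $\Ha^\alpha$-null.

Let $p\in\partial E\cap U_0$ lie outside these null sets for all $h$ and $i$, and let $E_k\to E_\infty$ be dyadic rescalings at $p$. For $h\in\mathbb Q$, the deficits of $E_k\cup T_hE_k$ and $E_k\cap T_hE_k$ tend to zero on every ball. So $E_\infty\cup T_hE_\infty$ and $E_\infty\cap T_hE_\infty$ are minimizers. By (P1), the same holds for all real $h$.
\end{proof}

\begin{prop}\label{struct}
If an entire minimizer $E$ has property {\rm(T)}, then each point of $\partial E$ has a neighbourhood in which either $T\chi_E=0$ or $\partial E$ is a Lipschitz $t$-graph. In particular, $\Sg(E)$ is empty if $n\le3$, and has dimension at most $2n-6$ if $n\ge4$.
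\end{prop}

\begin{proof}
Write $\Sigma=\Sigma(E)$, and let $\Rg_i$ be the connected components of $\Rg(E)$. By \eqref{null}, removing a translate of $\Sigma$ from a connected hypersurface leaves a connected dense subset. Also $\R^{2n+1}\setminus\Sigma$ is simply connected, because almost every Euclidean translate of a smooth disc misses $\Sigma$.

\textbf{Step 1.} \emph{Decomposition} (compare \cite{BG}). Each $\Rg_i$ is a connected hypersurface, closed in $\R^{2n+1}\setminus\Sigma$. So it separates this manifold into two open sets. Let $E_i$ be the one that agrees with $E$ near $\Rg_i$. By \eqref{null}, $\Sigma$ is removable for derivatives of bounded functions, so $\nabla_H\chi_{E_i}$ is the restriction of $\nabla_H\chi_E$ to $\Rg_i$.

If $F$ is a competitor for $E_i$ in $U$, then $\chi_E-\chi_{E_i}+\chi_F$ is a competitor for $\chi_E$. Its variation is at most $\sigma_E(U)-\sigma_{E_i}(U)+\sigma_F(U)$. Hence $E_i$ is an entire minimizer. By (P1), the sets $\partial E_i=\overline{\Rg_i}$ form a locally finite family, and their union is $\partial E$.

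\textbf{Step 2.} \emph{If $\Rg_i$ meets $T_h\Rg_k$, then $\partial E_i=T_h\partial E_k$.} Let $p$ be a common point, let $E'=T_hE$, and let $\nu,\nu'$ be the horizontal normals of $E,E'$ at $p$.

If $\nu\ne\pm\nu'$, the blow-up of the minimizer $E\cap E'$ at $p$ is a vertical wedge. This contradicts Lemma \ref{vert}.

If $\nu=-\nu'$, then $E\cap E'$ and the complement of $E\cup E'$ have density zero at $p$. By (P1), both are negligible near $p$.

If $\nu=\nu'$, then $E\cap E'$ has a smooth boundary near $p$, by Theorem \ref{flat}. By (P4), this boundary coincides near $p$ with both $\partial E$ and $\partial E'$.

In the last two cases $\partial E=\partial E'$ near $p$. So $\Rg_i\cap T_h\Rg_k$ is open and closed in the connected set $\Rg_i\setminus T_h\Sigma$. Hence $\partial E_i\subset T_h\partial E_k$, and the reverse inclusion follows by symmetry.

\textbf{Step 3.} \emph{If $\varpi\not\equiv0$ on $\Rg_i$, then $\partial E_i$ is locally a Lipschitz $t$-graph.} Passing to the complement if necessary, assume $\varpi(q)>0$ for some $q\in\Rg_i$. For small $h>0$ we have $T_hq\notin\overline{E_i}$. By Step 2, $T_h\Rg_i$ misses $\Rg_i$. So the connected set $T_h\Rg_i\setminus\Sigma$ misses $\partial E_i$, and lies outside $\overline{E_i}$.

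By density, $T_h\Rg_i\cap E_i=\emptyset$ for all small $h>0$. Therefore $\varpi\ge0$ on $\Rg_i$, and $\varpi>0$ by (P4). Now Theorem \ref{graph} applies to $E_i$ around every point.

\textbf{Step 4.} \emph{For $i$ as in Step 3 and $k\ne i$, the sets $\partial E_i$ and $\partial E_k$ are disjoint.} Suppose that $p$ belongs to both. The projection to $\R^{2n}$ of a non-empty open piece of $\Rg_k$ has positive $(2n-1)$-dimensional measure, while that of $\Sigma$ is null. So there are points $q\in\Rg_k$, arbitrarily close to $p$, whose vertical line misses $\Sigma$.

Since $\partial E_i$ is a $t$-graph near $p$, we have $q\in T_h\Rg_i$ for some small $h\ne0$. By Step 2, $\partial E_k=T_h\partial E_i$. So both $p$ and $T_{-h}p$ lie on $\partial E_i$. This contradicts the graph property.

By Steps 3 and 4, $\partial E$ is a Lipschitz $t$-graph near the closure of every component on which $\varpi\not\equiv0$. Near any other point, $\varpi=0$ almost everywhere, so $T\chi_E=0$ by Remark \ref{Lp}. The last assertion follows from Lemma \ref{vert}.
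\end{proof}

\subsection{Proof of Theorem \ref{main}}
We take $\Rg=\Rg(E)$, $\Ch=\Ch(E)$ and $\Sg=\Sg(E)$. Statement (i) follows from Theorem \ref{flat} and (P2).

Let $\alpha>m-4=2n-3$. If $\Ha^\alpha(\Sg)>0$, Lemmas \ref{red} and \ref{trans} give a blow-up $E_\infty$ with property (T) and $\Ha^\alpha(\Sg(E_\infty))>0$. This contradicts Proposition \ref{struct}, and (iii) is proved.

By Theorem \ref{L3} and Lemma \ref{dim}, $\Ha^{m-\gamma}(\Ch)=0$ for all $1<\gamma<3$, and also for $\gamma=3$ if $n\ge3$. This is (iv).

The first part of (ii) holds by definition. Now let $n\le3$ and $p\in\Ch$. We may assume that $E=\{t<u(z)\}$ near $p$. We claim that $\varpi(q)\to\infty$ as $q\to p$ in $\Rg$.

Otherwise there are $q_k\to p$ with $\varpi(q_k)$ bounded. Choose $r_k\to0$ with $\dist(q_k,p)/r_k\to0$, such that the rescaled sets $E_k$ converge to some $E_\infty$. The vertical translates of $E_\infty$ are nested, so $E_\infty$ has property (T). By Corollary \ref{usc} and Proposition \ref{struct}, $0\in\Ch(E_\infty)$. Theorem \ref{graph} gives $\varpi_{E_k}\ge c$ in a fixed neighbourhood of $0$. This means $r_k\varpi(q_k)\ge c$, a contradiction.

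On $\Rg$ we have $|\frac12Jz-Du|=1/\varpi$, and the projection of $\Ch$ is Lebesgue null. By the claim, $Du$ extends continuously to this projection, with value $\frac12Jz$. So $u$ is of class $C^1$, and $\Ch$ is the characteristic set of its graph. \qed

\subsection{Examples}\label{s:ex}

\begin{es}
Consider the well-known hyperbolic paraboloid bounding $E=\{t<\frac12\sum_ix_iy_i\}$. With $y=(y_1,\dots,y_n)$, we have
\[\nu_E=-|y|^{-1}\sum_iy_iX_{2i-1},\qquad\varpi=1/|y|.\]
The first formula defines a unit horizontal field on $\Hn\setminus\{y=0\}$, which is divergence free in distributions on $\Hn$. So $E$ is an entire minimizer, by calibration \cite{BSV}.

Here $\Ch(E)=\{y=0,\ t=0\}$. The Kor\'anyi distance is Euclidean on this plane, so $\dim\Ch(E)=n$. At each of its points the blow-up is $E$ itself. For $n=2$ the bound in Theorem \ref{main}(iv) is attained, which completes the proof of Corollary \ref{H2}. Moreover $\varpi^3d\sigma_E=|y|^{-2}dz$ is not locally integrable for $n=2$. So the range of exponents in Theorem \ref{L3} is optimal in $\mathbb H^2$.
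\end{es}

\begin{es}
For $n\ge4$, let $E_*\subset\R^{2n}$ be the product of the region bounded by the Simons cone with $\R^{2n-8}$. A calibration of $E_*$ lifts to a horizontal calibration of $E=E_*\times\R$. So $E$ is an entire minimizer, and $\dim\Sg(E)=2n-6$.
\end{es}

For $n\ge3$, the largest possible dimension of $\Ch\cup\Sg$ therefore lies between $\max\{n,2n-6\}$ and $2n-2$. We leave open its exact value, and the question whether $\Sg$ is always empty in $\mathbb H^2$ and $\mathbb H^3$.

\end{document}
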